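\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\baselineskip=17pt

\title{Polynomials without small fractional parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real polynomial without constant term is conjectured to come within $O(N^{-1+\epsilon})$ of an integer at one of the points $1,\dots,N$. We disprove this in every degree $d\geq 2$, by constructing polynomials which stay at distance $\gg N^{-1/2-1/(2d)}$ from the integers. We also show that for $k$ polynomials the exponent of simultaneous approximation is asymptotically at most half of Dirichlet's exponent $1/k$, even in degree two.
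\end{abstract}

\maketitle

\section{Introduction}

The study of small fractional parts of polynomials goes back to a paper of Hardy and Littlewood \cite{HL} from 1914. Let $\cP_d$ be the space of real polynomials of degree at most $d$ which vanish at $0$, and for $f\in\cP_d$ consider
\[
m(f;N):=\min_{1\leq n\leq N}\|f(n)\|,
\]
where $\|x\|$ is the distance from $x$ to the nearest integer. For linear $f$, Dirichlet's theorem gives $m(f;N)<1/N$. It has been conjectured (see \cite{Ba2} and the introduction to \cite{Ma}) that almost the same bound holds in every degree, namely that
\begin{equation}
\label{eq:Conj}
m(f;N)\ll_{d,\epsilon}N^{-1+\epsilon}\qquad\text{for all } f\in\cP_d .
\end{equation}
We show that \eqref{eq:Conj} is false for every $d\geq 2$.

\begin{Thm}
\label{MainThm}
Let $d\geq 2$. For every integer $N\geq d^d$ there is a polynomial $f\in\cP_d$ with
\begin{equation}
\label{eq:Main}
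m(f;N)>\frac17\,N^{-\frac12-\frac1{2d}} .
\end{equation}
Moreover, the polynomials which satisfy \eqref{eq:Main} for infinitely many $N$ form a dense $G_\delta$ subset of $\cP_d$.
\end{Thm}

By the second assertion, \eqref{eq:Conj} cannot be rescued by letting the implied constant depend on $f$. The examples are explicit. In degree two one may take, for any integer $Q\geq 2$,
\begin{equation}
\label{eq:Example}
f(x)=\frac{x^2}{Q}+\frac{x}{Q^2},
\end{equation}
which satisfies $\|f(n)\|\geq\frac12Q^{-3/2}$ for all $1\leq n\leq Q^2/2$.

To put the theorem in context, let $\theta(d)$ be the supremum of those $\theta$ for which $m(f;N)\ll_{d,\theta}N^{-\theta}$ holds throughout $\cP_d$. Heilbronn \cite{He} obtained the exponent $\frac12-\epsilon$ for the monomials $\alpha x^2$, and Zaharescu \cite{Za} improved this to $\frac47-\epsilon$. General polynomials were treated by Davenport \cite{Da}. Schmidt \cite{Sc} proved that $\theta(2)\geq\frac12$, and Baker \cite{Ba1} that $\theta(d)\geq 2^{1-d}$. Using the work of Bourgain, Demeter and Guth \cite{BDG} on Vinogradov's mean value theorem, Baker \cite{Ba3} later showed that $\theta(d)\geq 1/(2d(d-1))$ for $d\geq 8$. In the other direction, we are not aware of any earlier improvement on the trivial bound $\theta(d)\leq 1$. Theorem \ref{MainThm} gives
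\[
\theta(d)\leq\frac12+\frac1{2d}.
\]
Thus $\frac12\leq\theta(2)\leq\frac34$, and for $d\geq 8$ even the exponent $\frac47$ is unattainable.

The same question arises for several polynomials. For $f_1,\dots,f_k\in\cP_d$ put
\[
m(f_1,\dots,f_k;N):=\min_{1\leq n\leq N}\ \max_{1\leq i\leq k}\|f_i(n)\| .
\]
Improving on work of Schmidt \cite{Sc} and Baker (see \cite{Ba2}), Maynard \cite{Ma} proved that this is $\ll_{d,k}N^{-c_d/k}$ for some $c_d>0$ independent of $k$. Linear polynomials and random polynomials both suggest that every $c_d<1$ should be admissible. Our next result shows that the exponent $1/k$ is wrong for every $k$, and that $c_d\leq\frac12$ as soon as $d\geq2$.

\begin{Thm}
\label{SimThm}
Let $d\geq 2$ and $k\geq 1$, and let $N$ be large in terms of $d$ and $k$.
\begin{enumerate}[\upshape (a)]
\item There are $f_1,\dots,f_k\in\cP_d$ with
\[
m(f_1,\dots,f_k;N)\gg_{d,k}N^{-\frac{d+1}{2dk}} .
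\]
\item If $k\geq 3$, there are $f_1,\dots,f_k\in\cP_2$ with
\[
m(f_1,\dots,f_k;N)\geq\frac1{4\sqrt k}\,N^{-\frac1{2k-2}} .
\]
\item If $k\geq 3$, there are monomials $f_1,\dots,f_k\in\cP_2$ with
\[
\min_{1\leq|n|\leq N}\ \max_{1\leq i\leq k}\|f_i(n)\|\geq\frac1{4\sqrt k}\,N^{-\frac1{2k-3}} .
\]
\end{enumerate}
\end{Thm}

The examples of Theorem \ref{MainThm} rely on $n$ being positive, as it is in \eqref{eq:Conj}. Indeed, the polynomial \eqref{eq:Example} has $\|f(1-Q)\|=Q^{-2}$. Part (c) shows that for $k\geq4$ the exponent $1/k$ fails even if both signs are allowed.

We do not determine $\theta(d)$, and we do not disprove \eqref{eq:Conj} for a single monomial $\alpha x^d$. For monomials the usual examples take $\alpha=a/p$, where $p$ is a prime whose least nonresidue is large, such as those of Graham and Ringrose \cite{GR}. Under the Generalized Riemann Hypothesis, Ankeny's theorem \cite{An} shows that these examples exceed $1/N$ by at most a factor $O(\log^2N)$. Composite moduli do better, and rule out any bound of the form $(\log N)^A/N$.

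\begin{Thm}
\label{MonThm}
Fix $d\geq 2$. For every large $N$ there is a real number $\alpha$ with
\[
m(\alpha x^d;N)\geq\frac1N\exp\Big((\log d+o(1))\frac{\log N}{\log\log N}\Big).
\]
\end{Thm}

To prove Theorem \ref{MainThm} we take $f=P/q$, where $P$ permutes the residues modulo $q$. All small residues $b$ then occur as values of $P$, and the point is to control where they occur. We arrange for the inverse permutation to be a quadratic polynomial which is never positive at an integer. Small values are then taken only at or shortly before the multiples of $q$, and so none is taken in $[1,q/2]$. For $d=2$ this uses the familiar fact that $x+Qx^2$ and $x-Qx^2$ are mutually inverse modulo $Q^2$, which also underlies Nagata's automorphism \cite{Na}. Positivity is a well-known obstruction for quadratic forms in several variables (the setting of \cite{SSS}), and in Theorem \ref{SimThm} the Chinese Remainder Theorem transfers it to a single variable. Theorem \ref{MonThm} exploits the sparseness of powers modulo an integer with many prime factors; the spacings of the squares to such moduli were studied by Kurlberg and Rudnick \cite{KR}.

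Section 2 contains the auxiliary results, and the three theorems are deduced from them in the remaining sections.

\section{Ingredients}

Subscripts on the symbols $\ll$, $\gg$ and $O$ list the parameters on which the implied constants may depend. We write $e(x)=e^{2\pi ix}$, and $\omega(m)$ denotes the number of distinct prime factors of $m$. The space $\cP_d$ is identified with $\R^d$ by means of the coefficients, and the integer $d\geq2$ is fixed throughout.

Our polynomials are built from the Catalan numbers $C_0,C_1,C_2,\ldots=1,1,2,\ldots$, which are defined by $C_0=1$ and $C_j=\sum_{i<j}C_iC_{j-1-i}$. Given coprime positive integers $Q$ and $t$, let $\bar t$ be the least positive inverse of $t$ modulo $Q^d$, and set
\begin{equation}
\label{eq:Def}
P_{Q,t}(x):=\sum_{j=1}^dC_{j-1}\,\bar t^{\,2j-1}Q^{j-1}x^j,
\qquad
f_{Q,t}(x):=\frac{P_{Q,t}(x)}{Q^d}.
\end{equation}
Then $P_{Q,t}$ has integer coefficients and $f_{Q,t}\in\cP_d$. The choice $d=2$, $t=1$ gives \eqref{eq:Example}. Values $t>1$ are needed only for the second assertion of Theorem \ref{MainThm}.

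\begin{lem}
\label{lem:Inverse}
For every integer $n$ we have
\[
tP_{Q,t}(n)-QP_{Q,t}(n)^2\equiv n\pmod{Q^d}.
\]
\end{lem}

\begin{proof}
Let $c(x)=\sum_{j=1}^dC_{j-1}x^j$. For $2\leq j\leq d$, the coefficient of $x^j$ in $c(x)^2$ equals $C_{j-1}$ by the recurrence. Hence
\[
c(x)-c(x)^2=x+x^{d+1}r(x)
\]
for some $r\in\Z[x]$. Now $c(Qn)=QP_{Q,1}(n)$. Putting $x=Qn$ and dividing by $Q$, we obtain
\[
P_{Q,1}(n)-QP_{Q,1}(n)^2=n+Q^dn^{d+1}r(Qn),
\]
which is the case $t=1$. In general $P_{Q,t}(n)\equiv tP_{Q,1}(\bar t^{\,2}n)\pmod{Q^d}$, and so
\[
tP_{Q,t}(n)-QP_{Q,t}(n)^2
\equiv t^2\Big(P_{Q,1}(\bar t^{\,2}n)-QP_{Q,1}(\bar t^{\,2}n)^2\Big)
\equiv n\pmod{Q^d}. \qedhere
\]
\end{proof}

The following consequence is the heart of the argument. It says that if $\|f_{Q,t}(n)\|$ is small, then $n/Q^d$ is an integer or lies slightly \emph{below} one.

\begin{pro}
\label{prop:Positive}
Let $1\leq t\leq Q$ with $(t,Q)=1$. For every integer $n$ there is a real number $\rho$ such that
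\[
\frac n{Q^d}+\rho\in\Z
\qquad\text{and}\qquad
0\leq\rho\leq 2Q^{d+1}\|f_{Q,t}(n)\|^2 .
\]
\end{pro}

\begin{proof}
Let $b$ be a residue of $P_{Q,t}(n)$ modulo $Q^d$ of least absolute value, so that $|b|=Q^d\|f_{Q,t}(n)\|$. Put
\[
\rho=\frac{Qb^2-tb}{Q^d}.
\]
By Lemma \ref{lem:Inverse}, $n/Q^d+\rho$ is an integer. Since $b$ is an integer and $t\leq Q$, we have $|tb|\leq Qb^2$. Therefore $0\leq\rho\leq 2Qb^2/Q^d$, which is the stated bound.
\end{proof}

Next we show that, modulo polynomials with integer coefficients, the family \eqref{eq:Def} is dense in $\cP_d$.

\begin{lem}
\label{lem:Dense}
Let $\alpha_1,\dots,\alpha_d$ be real numbers and let $\epsilon>0$. There exist a prime $t$ and arbitrarily large integers $Q$ coprime to $t$ such that, for each $1\leq j\leq d$, the coefficient $\gamma_j$ of $x^j$ in $f_{Q,t}$ satisfies $\|\gamma_j-\alpha_j\|<2\epsilon$.
\end{lem}

\begin{proof}
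For a prime $t$ and an integer $y$ not divisible by $t$, put
\[
\beta_j(y):=-\frac{C_{j-1}\,y^{d+1-j}}{t^{2j-1}}\qquad(1\leq j\leq d).
\]
We first find $t$ and $y$ with $\|\beta_j(y)-\alpha_j\|<\epsilon$ for all $j$. The classical bound for Gauss sums states that
\[
\bigg|\sum_{y=1}^{t}e\Big(\frac{hy^d}t\Big)\bigg|\leq(d-1)\sqrt t\qquad\text{whenever } t\nmid h .
\]
By Weyl's criterion, the points $\beta_1(y)=-y^d/t$ with $1\leq y<t$ become equidistributed modulo $1$ as $t\to\infty$ through the primes. We may therefore fix a prime $t>\max(d,C_{d-1},1/\epsilon)$ and an integer $y$, not divisible by $t$, with $\|\beta_1(y)-\alpha_1\|<\epsilon$.

We now treat $j=2,\dots,d$ in turn. Replacing $y$ by $y+wt^{2j-2}$, where $w\in\Z$, leaves $\beta_1,\dots,\beta_{j-1}$ unchanged modulo $1$. Since $2(2j-2)\geq 2j-1$, it changes $\beta_j$ modulo $1$ by
\[
-\frac{C_{j-1}(d+1-j)\,y^{d-j}\,w}{t}.
\]
The factor multiplying $w$ in the numerator is coprime to $t$. So a suitable $w$ gives $\|\beta_j-\alpha_j\|\leq 1/t<\epsilon$, and after the last step $y$ has the required properties.

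Finally, let $Q$ be any positive integer with $Qy\equiv1\pmod{t^{2d-1}}$. If $A$ and $B$ are coprime positive integers, $A\bar A\equiv1\pmod B$ and $B\bar B\equiv 1\pmod A$, then
\[
\frac{\bar A}{B}+\frac{\bar B}{A}\equiv\frac1{AB}\pmod 1 .
\]
Taking $A=t^{2j-1}$ and $B=Q^{d+1-j}$, we find that
\[
\gamma_j=\frac{C_{j-1}\,\bar t^{\,2j-1}}{Q^{d+1-j}}
\equiv\beta_j(y)+\frac{C_{j-1}}{t^{2j-1}Q^{d+1-j}}\pmod 1 .
\]
The last term is less than $\epsilon$ once $Q$ is large.
\end{proof}

Our last ingredient is used only for monomials.

\begin{lem}
\label{lem:Powers}
Let $q$ be a product of $r$ distinct primes, each congruent to $1$ modulo $d$, and put
\[
B:=\frac{d^r}4\prod_{p\mid q}\Big(1+\frac{d-1}p\Big)^{-1}.
\]
Then there is an integer $a$ such that $\|an^d/q\|>B/q$ whenever $q\nmid n$.
\end{lem}

\begin{proof}
Choose $a$ uniformly at random among the reduced residues modulo $q$. If the congruence $an^d\equiv b\pmod q$ is soluble in $n$, then $ba^{-1}$ is a $d$-th power modulo every prime $p\mid q$. For the primes $p\nmid b$ these events are independent, and each has probability $1/d$. The congruence is thus soluble with probability at most
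\[
d^{-r+\omega((b,q))}=d^{-r}\sum_{m\mid(b,q)}(d-1)^{\omega(m)} .
\]
The sum of these probabilities over $1\leq|b|\leq B$ is at most
\[
2Bd^{-r}\sum_{m\mid q}\frac{(d-1)^{\omega(m)}}m=\frac12 .
\]
Hence there is an $a$ for which none of these $b$ is attained. As $q$ is squarefree and $(a,q)=1$, the residue $b=0$ is attained only when $q\mid n$.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}

Write $\sigma=\frac12+\frac1{2d}$, and note that $\sigma\leq\frac34$. Let $1\leq t\leq Q$ be coprime integers, let $1\leq n\leq Q^d/2$, and take $\rho$ from Proposition \ref{prop:Positive}. The integer $n/Q^d+\rho$ is positive, so it is at least $1$, and therefore $\rho\geq\frac12$. Comparing this with the upper bound for $\rho$ gives
\begin{equation}
\label{eq:Key}
\|f_{Q,t}(n)\|\geq\frac12\,Q^{-(d+1)/2}\qquad\text{for all }1\leq n\leq Q^d/2 .
\end{equation}

Given $N\geq d^d$, choose $t=1$ and $Q=\lceil(2N)^{1/d}\rceil$. Then $N\leq Q^d/2$ and $Q\leq(1+\frac1d)(2N)^{1/d}$. Since $(1+\frac1d)^{d+1}$ decreases with $d$, we have
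\[
2Q^{(d+1)/2}\leq 2\Big(1+\frac1d\Big)^{(d+1)/2}(2N)^{\sigma}
\leq 2\Big(\frac32\Big)^{3/2}2^{3/4}N^\sigma<7N^\sigma .
\]
By \eqref{eq:Key}, the polynomial $f_{Q,1}$ satisfies \eqref{eq:Main}. This proves the first assertion.

For the second, let $U_M$ be the set of $f\in\cP_d$ which satisfy \eqref{eq:Main} for at least one integer $N\geq M$. This set is open, because $m(f;N)$ is a continuous function of $f$. If $t$ is fixed, $Q$ is large and coprime to $t$, and $N=\lfloor Q^d/2\rfloor$, then $N\geq M$ and $Q^d\leq 3N$. So \eqref{eq:Key} gives
\[
m(f_{Q,t};N)\geq\frac12(3N)^{-\sigma}>\frac17N^{-\sigma}.
\]
Thus $U_M$ contains $f_{Q,t}+g$ for every $g\in\cP_d$ with integer coefficients. It follows from Lemma \ref{lem:Dense} that $U_M$ is dense in $\cP_d$. The polynomials satisfying \eqref{eq:Main} infinitely often are exactly those in $\bigcap_{M\geq1}U_M$, and by Baire's theorem this is a dense $G_\delta$ set. \qed

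\section{Proof of Theorem \ref{SimThm}}

In each part we use a real parameter $Q$ which tends to infinity with $N$. By the prime number theorem we may choose distinct primes $p_1,\dots,p_k$ in $[Q,2Q]$.

We begin with (a). Let $Q=(2N)^{1/(dk)}$ and $q=(p_1\cdots p_k)^d$, so that $q\geq 2N$. The integers $q/p_i^d$ have greatest common divisor $1$, and hence there are integers $a_1,\dots,a_k$ with
\[
\frac{a_1}{p_1^d}+\dots+\frac{a_k}{p_k^d}=\frac1q .
\]
Define $f_i(x)=f_{p_i,1}(a_ix)$, and let $1\leq n\leq N$. We apply Proposition \ref{prop:Positive} to each $f_{p_i,1}$ at the point $a_in$ and add the results. This yields numbers $\rho_i$ with
\[
\frac nq+\rho_1+\dots+\rho_k\in\Z
\qquad\text{and}\qquad
0\leq\rho_i\leq 2(2Q)^{d+1}\|f_i(n)\|^2 .
\]
As $0<n/q\leq\frac12$, some $\rho_i$ is at least $1/(2k)$. For this index,
\[
\|f_i(n)\|\geq\frac{(2Q)^{-(d+1)/2}}{2\sqrt k}\gg_{d,k}N^{-\frac{d+1}{2dk}},
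\]
which proves (a).

Parts (b) and (c) are proved together. Put $s=k-2$, and define $Q$ and a monomial $g$ by
\[
\begin{aligned}
N&=Q^{s+1}, & g(x)&=\frac{x}{4N} &&\text{in case (b)},\\
N&=Q^{s+1/2},\quad & g(x)&=\frac{x^2}{4N^2} &&\text{in case (c)}.
\end{aligned}
\]
Let $c=1/(4\sqrt k)$ and $\delta=cQ^{-1/2}$. In either case $\delta$ is the lower bound to be proved. With $L=\lceil\sqrt Q\rceil$, we take
\[
f_i(x)=\frac x{p_i}\quad(1\leq i\leq s),\qquad
f_{k-1}(x)=g(x)+\sum_{i=1}^s\frac{x^2}{p_i},\qquad
f_k(x)=Lf_{k-1}(x).
\]
In case (c) all of these are monomials.

Suppose that $\|f_i(n)\|<\delta$ for all $i$, where $1\leq n\leq N$ in case (b) and $1\leq|n|\leq N$ in case (c). In both cases $0<g(n)\leq\frac14$. For $i\leq s$, let $u_i$ be a residue of $n$ modulo $p_i$ of least absolute value. Then $|u_i|<\delta p_i$, and so $u_i^2/p_i<2c^2$. Now $f_{k-1}(n)$ is congruent modulo $1$ to
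\[
X:=g(n)+\sum_{i=1}^s\frac{u_i^2}{p_i},
\]
and $0<X<\frac14+2sc^2<\frac12$. Therefore $X=\|f_{k-1}(n)\|<\delta$. Since $L\leq2\sqrt Q$, this gives $0<LX<2c\leq\frac12$, and hence $LX=\|f_k(n)\|<\delta$. We conclude that
\begin{equation}
\label{eq:Small}
X<\frac cQ\leq\frac1{4Q}.
\end{equation}

Every term of $X$ is nonnegative, so each of them obeys the bound \eqref{eq:Small}. As $p_i\leq 2Q$, all the $u_i$ vanish. Thus $p_1\cdots p_s$ divides $n$, and $|n|\geq Q^s$. In both cases this implies that $g(n)\geq 1/(4Q)$, contradicting \eqref{eq:Small}. \qed

\section{Proof of Theorem \ref{MonThm}}

Let $p_1<p_2<\cdots$ be the primes congruent to $1$ modulo $d$, and let $r$ be the least integer for which $q=p_1\cdots p_r$ exceeds $N$. Then $q\leq Np_r$, and the prime number theorem for arithmetic progressions gives
\[
p_r\ll_d\log N
\qquad\text{and}\qquad
r=(1+o(1))\frac{\log N}{\log\log N}.
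\]
By Mertens' theorem,
\[
\prod_{p\mid q}\Big(1+\frac{d-1}p\Big)\leq\prod_{p\leq p_r}\Big(1+\frac1p\Big)^{d-1}\ll_d(\log\log N)^{d-1}.
\]
Take $\alpha=a/q$, with $a$ as in Lemma \ref{lem:Powers}. No integer $1\leq n\leq N$ is divisible by $q$, so
\[
m(\alpha x^d;N)>\frac Bq\gg_d\frac{d^r}{N\log N\,(\log\log N)^{d-1}} .
\]
The theorem follows on inserting the estimate for $r$. \qed

\end{document}
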